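\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cM}{\mathcal{M}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Ill-posedness at the peaked Stokes wave]{Ill-posedness of the water wave equations\\ at the peaked Stokes wave}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Euler equations for periodic gravity waves on deep water are ill-posed at the Stokes wave of greatest height. The spectrum of the linearized operator in the energy space is the whole complex plane. For the nonlinear equations, a generic surface pressure, however weak, smooth and distant from the crest, cannot be accommodated by a regular corner on any time interval, even if the position, orientation and angle of the corner are free to change. The proofs rest on a Liouville theorem for the linearized corner flow, which we obtain from a difference equation in the Mellin variable.
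\end{abstract}

\maketitle

\section{Introduction}

Two-dimensional irrotational gravity waves on deep water are described by a conformal map $z(w,t)$ from the half-plane $\Im w<0$ onto the fluid and by a complex potential $\Phi(w,t)$. Let $V=\Phi_w/z_w$ be the complex velocity and normalize gravity to one. The conditions on the free surface $w=\xi\in\R$ are
\begin{equation}\label{euler}
\Im\left(z_t\bar z_\xi+\Phi_\xi\right)=0,\qquad
\Re\left(\Phi_t-Vz_t\right)+\tfrac12|V|^2+\Im z+p=0,
\end{equation}
where $p$ is the pressure applied to the surface. We consider flows of spatial period $\Lambda$, for which $z-\Lambda w/(2\pi)$ and $\Phi-w$ are bounded, holomorphic and $2\pi$-periodic in $w$.

In their own frame, traveling waves are steady solutions with $p=0$ and $\Phi=w$. If $V=qe^{i\theta}$ on the surface, then
\begin{equation}\label{steady}
(q^3)_\xi=3\sin\theta,\qquad K\theta=(\log q)_\xi,
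\end{equation}
where $K=\partial_\xi H$ and $H$ is the periodic Hilbert transform, with $H\cos=\sin$. Toland \cite{T78} constructed the wave of greatest height. Its crest is a corner of $120^\circ$ \cite{AFT,P82}, and the expansion at the crest was obtained by Amick and Fraenkel \cite{AF}. We use the following part of these results. There is a steady solution $z_*$ with $z_*(0)=0$ such that $V_*=1/z_*'$ is bounded and continuous in $\Im w\le0$. The function $q$ is even, $\theta$ is odd, both are smooth on $(0,2\pi)$ with $q>0$ and $|\theta|<\pi/2$, and
\begin{equation}\label{stokes}
q(0)=0,\qquad \theta(\xi)=\frac\pi6+O(\xi^\alpha)\quad\text{as }\xi\downarrow0
\end{equation}
for some $\alpha>0$. We fix any such solution and call it the peaked Stokes wave.

Dynamics near peaked waves has mostly been studied in model equations. For the reduced Ostrovsky equations, Geyer and Pelinovsky proved linear instability \cite{GP19} and found that the spectrum of the linearized operator fills a vertical strip \cite{GP20}. They identified the absence of a well-posedness theory containing the peaked wave as a main obstacle to nonlinear results. Such a theory is available for the Camassa--Holm equation, where a perturbed peak survives for some time while the slope near it grows \cite{NP}.

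The full equations \eqref{euler} are locally well-posed for smooth surfaces \cite{W97}. Kinsey and Wu \cite{KW} and Wu \cite{W19} extended the theory to a class that contains crests with interior angles below $90^\circ$, and Agrawal \cite{A20} showed that these crests persist. The Stokes corner lies outside this class. Steep smooth waves are known from computations to have instabilities concentrated at the crest \cite{LC,LT,KLSD}. Analytical results on their onset were obtained by Lin \cite{L09} for solitary waves and by Dyachenko and Pelinovsky \cite{DP} for periodic waves. Deconinck, Dyachenko and Semenova \cite{DDS} conjectured from numerical growth rates that the evolution problem is ill-posed at the peaked wave. Kozlov and Lokharu \cite{KL} analyzed the linearization of the steady problem at waves of greatest height. We know of no published result on the time-dependent problem at the peaked wave itself.

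Our purpose is to prove that \emph{the water wave equations are not locally solvable near the peaked Stokes wave in the class of waves with a regular corner}. At the linear level, \emph{the vertical strip of \cite{GP20} is replaced by the whole complex plane}.

The difference from the models has a simple origin. Their characteristics need an infinite time to reach the peak, whereas fluid particles pass through the Stokes crest in finite time. The linearized corner flow has two log-periodic solutions of infinite energy, which go back to Longuet-Higgins and Fox \cite{LF}. A regular corner must contain neither of them, and this is one condition too many.

The proof turns this count into a nonlinear obstruction. We first estimate the linearized equations at large frequencies, near the crest and away from it. A compactness argument then leads to the exact corner flow, for which Lemma \ref{lem-liouville} gives two Liouville theorems. The first yields a polynomial bound for the overdetermined linear problem, and this bound controls the nonlinear terms. The second shows that the extra condition is sensitive to every part of the surface. The weighted spaces at the crest are those of Kondrat'ev \cite{K67}. The use of adjoint solutions and Baire's theorem to rule out solvability follows H\"ormander \cite{H60}, and the first Liouville argument is in the spirit of Coburn's lemma for Toeplitz operators \cite{C66}.

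Section 2 introduces the linearized operator and states the two main theorems. They are proven in Sections 3 and 4. A lemma on difference equations is proven in the appendix.

\section{Main results}

From now on, $q$ and $\theta$ refer to the peaked wave. The travel time $\tau=\int_0^\xi q^{-2}d\xi$ is finite by \eqref{steady} and \eqref{stokes}. We use it as a coordinate on a circle of length $S$, with the crest at $\tau=0$. Set
\[
G=q^2K=\partial_\tau H,\qquad b=q^{-1}\cos\theta-q^2\theta_\xi .
\]
The function $b$ is the inward normal derivative, in the $w$-plane, of the pressure $-\frac12|V_*|^2-\Im z_*$. The pressure is superharmonic, vanishes on the surface and tends to $+\infty$ with depth. Hence $b>0$ away from the crest by Hopf's lemma.

For a solution of \eqref{euler}, put $Z=z-z_*$, $W=\Phi-w$, $v=V-V_*$, and introduce the usual good unknowns (see \cite{L05})
\[
u=(\psi,h),\qquad \psi=\Re(W-V_*Z),\qquad h=\Im(V_*Z).
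\]
To first order, $\psi$ is the perturbation of the potential and $h/q$ is the normal displacement of the surface. Since $W-V_*Z$ is bounded and holomorphic, $K\psi-h_\xi=-\Im W_\xi$. The identity $\Phi_\xi=Vz_\xi$ gives $v=V_*(W_\xi-V_*Z_\xi-vZ_\xi)$, and then \eqref{steady} gives
\[
\Re(\bar V_*v)+\Im Z=\psi_\tau+bh-\Re(vZ_\tau).
\]
Therefore \eqref{euler} takes the exact form
\begin{equation}\label{exact}
u_t+Lu=\left(-p+\Re[v(Z_t+Z_\tau)]-\tfrac12|v|^2,\ -\Im[Z_t\bar Z_\tau]\right),
\end{equation}
where
\begin{equation}\label{L}
Lu=(\psi_\tau+bh,\ h_\tau-G\psi).
\end{equation}
The linearized kinetic and potential energies define the Hilbert space $X$ with the norm
\[
\|u\|_X^2=\|\psi\|_{H^{1/2}(d\xi)}^2+\int b|h|^2d\tau .
\]
The linearized operator is $A=-L$ with the maximal domain $\dom(A)=\{u\in X: Lu\in X\}$. Here and below, $Lu$ is understood in the sense of distributions away from the crest, so that no condition is imposed at the crest.

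For the nonlinear problem we use the following class. The conformal map is normalized by placing the crest at $\xi=0$.

\begin{definition}\label{def-peaked}
A solution of \eqref{euler} on $(-\infty,T]$ is called \emph{peaked} if $z$ and $\Phi$ are continuous up to the surface and smooth in $(\xi,t)$ with $z_\xi\ne0$ for $\xi\notin2\pi\Z$, the function $\Phi(0,t)$ is real and smooth, and
\[
z=z_0(t)+c_1(t)(i\xi)^{s_1(t)}(1+R_1),\qquad
V=v_0(t)+c_2(t)(i\xi)^{s_2(t)}(1+R_2)
\]
near $\xi=0$. Here $z_0$, $v_0$, $c_{1,2}\neq0$ and $s_{1,2}>0$ are smooth functions of $t$, and there is $\alpha'>0$ such that $|\partial_t^k(\xi\partial_\xi)^jR_{1,2}|\le C_{jk}|\xi|^{\alpha'}$ for all $j,k\ge0$.
\end{definition}

Fix any closed interval $I\subset(0,\Lambda)$ of positive length. Let $C_I^\infty$ be the Fr\'echet space of smooth real $\Lambda$-periodic functions supported in $I+\Lambda\Z$, and write $P_*=P(\Re z_*)$ for $P\in C_I^\infty$. A subset is residual if it contains a dense $G_\delta$ set.

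\begin{theorem}\label{thm-linear}
For every $\lambda\in\C$, the range of $A-\lambda$ is not dense in $X$. In particular,
\[
\sigma(A)=\C .
\]
Moreover, there is a residual set $\cP\subset C_I^\infty$ such that, for every $P\in\cP$ and every $T>0$, the problem $u_t+Lu=0$, $u(0)=(P_*,0)$ has no solution in $C([0,T];X)$.
\end{theorem}

\begin{theorem}\label{thm-nonlinear}
Let $P\in\cP$, $\varepsilon\in\R$, $T>0$, and
\begin{equation}\label{gust}
p=0\quad\text{for }t\le0,\qquad p=\varepsilon e^{-1/t}P(\Re z)\quad\text{for }t>0 .
\end{equation}
If $\varepsilon\ne0$, then \eqref{euler} has no peaked solution on $(-\infty,T]$ that equals the peaked Stokes wave for $t\le0$. If $\varepsilon=0$, the peaked Stokes wave is the only such solution.
\end{theorem}

\begin{remark}
Problems with corners often lack smooth solutions merely because the initial data violate a compatibility condition. We perturb by a pressure in order to exclude this explanation. All derivatives of \eqref{gust} vanish at $t=0$, so the compatibility condit𝑖ons of every order hold. Theorem \ref{thm-nonlinear} also assumes no continuity or uniformity with respect to $\varepsilon$.
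\end{remark}

\begin{remark}
By Lemmas \ref{lem-crest} and \ref{lem-resolvent}, $A$ has no eigenvalues with $\Re\lambda\ge C_0\log(2+|\lambda|)$. This region is residual spectrum, as is the open strip for the truncated operator in \cite{GP20}.
\end{remark}

\begin{remark}
We do not determine what replaces the corner. Solutions whose crest immediately becomes rounded, or less regular than Definition \ref{def-peaked} allows, are not excluded.
\end{remark}

\section{Proof of Theorem \ref{thm-linear}}

Let $d$ be the distance to the crest in the variable $\tau$. A function $g$ has \emph{order} $a$ if $|\partial^jg|\le C_jd^{a-j}$ for all $j\ge0$. Every estimate involving such a function will depend on only finitely many of the $C_j$. Interior Schauder estimates for \eqref{steady} on dyadic intervals show that $\theta$ has order zero. Interpolating with \eqref{stokes} and decreasing $\alpha\le1$, we find near the crest that
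\begin{equation}\label{asym}
\begin{aligned}
z_*&=-i(3i\xi/2)^{2/3}(1+\rho_1),\qquad& V_*&=(3i\xi/2)^{1/3}(1+\rho_2),\\
\xi&=\tfrac1{12}\tau^3(1+\rho_3),& b&=\sqrt3\,|\tau|^{-1}(1+\rho_4),
\end{aligned}
\end{equation}
where the $\rho_j$ have order $\alpha$.

To study $\lambda+L$, we write $\lambda=\omega\mu$ and $x=\omega\tau$ with $\omega\ge1$. The circle then has length $\ell=\omega S$. We keep the letters $d,b,G,L$ for $\omega d,\ b/\omega,\ G/\omega,\ L/\omega$, and all constants in Steps 1 and 2 are independent of $\omega$.

The operator $-\pi G$ has the kernel
\[
\mathcal K(x,x')=\frac{\xi_x(x)\,\xi_x(x')}{4\sin^2\frac12\left(\xi(x)-\xi(x')\right)}.
\]
With $d'=d(x')$, it follows from \eqref{asym} that
\begin{equation}\label{kernel}
\mathcal K=
\begin{cases}
(x-x')^{-2}+O(d^{-2}),& |x-x'|\le d/2,\\
O\left(d^2d'^2(d+d')^{-6}\right),&\text{otherwise}.
\end{cases}
\end{equation}
Each derivative of an $O$-term in $x$ or $x'$ costs a factor $1/d$ or $1/d'$, respectively. In particular, $G$ maps functions of order $a\in(-3,3)$ to functions of order $a-1$.

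Define the spaces $Y_\sigma$ and $Y_\sigma^1$ by
\[
\|u\|_{Y_\sigma}^2=\int|u|^2d^{-2\sigma-1}dx,\qquad
\|u\|_{Y_\sigma^1}=\|u\|_{Y_\sigma}+\|u'\|_{Y_{\sigma-1}} .
\]
Then $|u|\le Cd^\sigma\|u\|_{Y^1_\sigma}$. The operator $L$ is elliptic away from the crest, since its principal symbol is triangular with $ik$ on the diagonal. Let $|\sigma|<3$. Summing local estimates over dyadic intervals with the help of \eqref{kernel}, we see that $L:Y_\sigma^1\to Y_{\sigma-1}$ is bounded, and that $u\in Y_\sigma$, $Lu\in Y_{\sigma-1}$ imply $u\in Y_\sigma^1$.

Let $L^t$ be the transpose of $L$ for the bilinear pairing $\langle u,g\rangle=\int(\psi g_1+hg_2)\,dx$. Since the wave is symmetric,
\begin{equation}\label{sharp}
L^tu^\sharp=(Lu)^\sharp,\qquad u^\sharp(x):=(h(-x),\psi(-x)).
\end{equation}

The proof now proceeds in four steps.

\subsection*{Step 1: Estimates at the crest}

The model of $L$ at the crest is the operator on the line
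\[
L_0u=\left(\psi'+\sqrt3\,|x|^{-1}h,\ h'-G_0\psi\right),
\]
where $G_0$ is $\partial_x$ composed with the Hilbert transform in the variable $x^3$. For $|\Re\sigma|<3$, the classical formulas for the Hilbert transform of powers show that $G_0$ multiplies $|x|^\sigma$ by $G_e(\sigma)/|x|$ and $|x|^\sigma\sgn x$ by $G_o(\sigma)/|x|$, where
\[
G_e(\sigma)=-\sigma\tan\frac{\pi\sigma}6,\qquad G_o(\sigma)=\sigma\cot\frac{\pi\sigma}6 .
\]
Let $\hat g(\sigma)=\int_0^\infty g(x)x^{-\sigma-1}dx$, and let the subscripts $e,o$ denote even and odd parts. Then $|x|L_0$ acts on
\[
U_e=(\hat\psi_e,\hat h_o),\qquad U_o=(\hat\psi_o,\hat h_e)
\]
by the matrices
\[
L_{e,o}(\sigma)=\begin{pmatrix}\sigma&\sqrt3\\-G_{e,o}(\sigma)&\sigma\end{pmatrix}.
\]
On the imaginary axis,
\[
\det L_e(ik)=\sqrt3\,k\tanh\frac{\pi k}6-k^2,\qquad
\det L_o(ik)=\sqrt3\,k\coth\frac{\pi k}6-k^2 .
\]
Since $\sqrt3\pi<6$, the first determinant vanishes only at $k=0$, to second order. The second has only the simple zeros $k=\pm\beta$, where $\beta\tanh(\pi\beta/6)=\sqrt3$. These zeros correspond to the space $\cM$ of solutions of $L_0u=0$ spanned by
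\begin{equation}\label{modes}
(1,0),\qquad \left(\sqrt3\log|x|,\,-\sgn x\right),\qquad
|x|^{\pm i\beta}\left(\sqrt3\sgn x,\,\mp i\beta\right).
\end{equation}
Both determinants equal $\sigma^2+O(1+|\sigma|)$ for $|\Re\sigma|\le1$. We may therefore fix $\delta\in(0,\alpha/4)$ so small that they have no other zeros in $|\Re\sigma|\le\delta$. By Plancherel's theorem, $L_0:Y_\sigma^1(\R)\to Y_{\sigma-1}(\R)$ is an isomorphism for $\sigma=\pm\delta$.

Perturbations that are regular at the crest belong to the space
\[
\mathcal D=Y_\delta^1\oplus\C\,(1,0).
\]
We also need the weak norm $\cN(u)=\int(1+d)^{-3}|u|\,dx$.

\begin{lemma}\label{lem-crest}
Let $\sigma=\pm\delta$, $|\mu|\le1$ and $u-(c,0)\in Y^1_\sigma$, where $c=0$ if $\sigma<0$. If $f=(\mu+L)u$, then for every $R\geq1$,
\begin{equation}\label{crest}
|c|+\|u-(c,0)\|_{Y^1_\sigma(d<R)}\le C_R\left(\cN(u)+\|f\|_{Y_{\sigma-1}}\right).
\end{equation}
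Moreover, $\dom(A)\subset\mathcal D$.
\end{lemma}

\begin{proof}
For every $r>0$, interior elliptic estimates and \eqref{kernel} bound the $H^1$ norm of $u$ on $\{r/2<d<R\}$ as required. Let $\chi_r$ be a cutoff equal to one for $d\le r$ and to zero for $d\ge2r$. On its support we use the coordinate $y=\omega(12\xi)^{1/3}$, for which $dy/dx=1+O(r^\alpha)$. In this coordinate $G$ coincides with $G_0$, up to the factor $dy/dx$ and a kernel that is smooth in $\xi$. Commutators with $\chi_r$ are controlled by the interior estimate and \eqref{kernel}.

Put $J=\|\chi_ru-(c,0)\|_{Y^1_\sigma(\R)}$. Since $L_0(c,0)=0$, we obtain
\[
J\le C\|L_0(\chi_ru)\|_{Y_{\sigma-1}(\R)}
\le C\|\chi_ru\|_{Y_{\sigma-1}}+Cr^\alpha J+C_r\left(\cN(u)+\|f\|_{Y_{\sigma-1}}\right).
\]
The contribution of $\{\chi_r=0\}$ to $J$ shows that $|c|r^{-\delta}\le CJ$. Hence $\|\chi_ru\|_{Y_{\sigma-1}}\le CrJ$, and \eqref{crest} follows by fixing $r$ small.

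Now let $\omega=1$ and $u\in\dom(A)$. Since $H^{1/2}$ embeds in every $L^p$ with $p<\infty$, we have $X\subset Y_{-\delta}\subset Y_{\delta-1}$. Thus $u\in Y^1_{-\delta}$, and $h\in Y_0$ by the definition of $X$. The calculation above shows that $L_0(\chi_ru)\in Y_{\delta-1}(\R)\cap Y_{-\delta-1}(\R)$. Moving the line of Mellin inversion from $\Re\sigma=-\delta$ to $\Re\sigma=\delta$, we get $\chi_ru-e\in Y^1_\delta(\R)$ for some $e\in\cM$. As $h\in Y_0$, the second component of $e$ vanishes. Hence $e=(c,0)$ by \eqref{modes}.
\end{proof}

\subsection*{Step 2: Estimates away from the crest}

In this step $|\mu|=1$ and $f=(\mu+L)u$. We assume that either $u\in\mathcal D$, or $u\in Y^1_{-\delta}$ and $f=0$. Set
\[
F=\omega^5\left(\|f\|_{Y_{\delta-1}}+\|f\|_{H^1(d>1)}\right),\qquad \Theta=\cN(u)+F .
\]
The first estimate says that $u$ decays on average, even where it oscillates without decaying.

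\begin{lemma}\label{lem-weak}
If $g$ has order $a<3$ and is supported in $\{d\ge1\}$, then
\begin{equation}\label{weak}
|\langle u,g\rangle|\le C\Theta .
\end{equation}
\end{lemma}

\begin{proof}
For $a\le-3$ this follows from the definition of $\cN$. For $|a|<3$, write
\[
\mu\langle u,g\rangle=\langle f,g\rangle-\langle u,L^tg\rangle .
\]
The first term is $O(F)$. The function $L^tg$ has order $a-1$ and is bounded on $\{d\le2\}$. Split it smoothly into a part supported in $\{d\le2\}$, which contributes $O(\cN(u))$, and a part supported in $\{d\ge1\}$. This reduces the claim for $a$ to the claim for $a-1$.
\end{proof}

The second is an energy estimate with a weight adapted to the direction of the flow. We cut the circle at the crest, so that $0<x<\ell$, and put
\[
m=x^{-1/2}\Big(1-\frac x\ell\Big)\ell^{3x/(2\ell)},\qquad
n=-\frac{m'}m=\frac1{2x}+\frac1{\ell-x}-\frac{3\log\ell}{2\ell},\qquad
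\nu=\Re\mu+n .
\]

\begin{lemma}\label{lem-energy}
If $\omega$ is large and $\Re\mu\ge3\ell^{-1}\log\ell$, then
\begin{equation}\label{energy}
\int_{d>2}d^{-3}|u|^2dx\le C\int_{d>2}\nu m^2\left(|\psi|^2+b|h|^2\right)dx\le C\Theta^2 .
\end{equation}
\end{lemma}

\begin{proof}
We have $\nu\ge|n|$ and $\nu\ge1/(2d)+\ell^{-1}\log\ell$. For $d\ge1$ we also have $\ell^{d/\ell}\le Cd$. It follows that $C^{-1}d^{-1/2}\le m\le Cd$ there, which gives the first inequality.

Let $\chi$ vanish for $d\le1$ and equal one for $d\ge2$. Since $|n|\le C d^{-1}\log(2+d)$, both $\chi m$ and $\sqrt\nu\chi m$ have order $2$. Let $H_0$ be the Hilbert transform on the $x$-line and $|D|=H_0\partial_x$. For any $M$ of order $2$ supported in $\{d\geq1\}\subset(0,\ell)$, we claim that
\begin{equation}\label{comm}
|MG\psi-H_0(M\psi')|\le C\Theta/d\qquad\text{on }\{d\ge1\}.
\end{equation}
Indeed, this difference is the integral of $\psi(x')$ against
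\[
-\frac1\pi\left(M(x)\mathcal K(x,x')-\frac{M(x')}{(x-x')^2}-\frac{M'(x')}{x-x'}\right).
\]
By \eqref{kernel} and Taylor's formula, the singularities on the diagonal cancel. After multiplication by $d(x)$, this kernel is bounded for $d'\le2$ and has order $1$ in $x'$ for $d'\ge1$, uniformly in $x$. Thus \eqref{comm} follows from Lemma \ref{lem-weak}.

Define functions on the line, supported in $(0,\ell)$, and their energy by
\[
(\tilde\psi,\tilde h)=\chi m\,u,\qquad \varphi=\sqrt\nu\,\tilde\psi,\qquad
\cE=\int\left(|\varphi|^2+\nu b|\tilde h|^2\right)dx .
\]
Call a function \emph{small} if, for every $\eta>0$ and all large $\omega$, its norm in $L^2(d\ge1)$ is at most $\eta\cE^{1/2}+C_\eta\Theta$. The functions $n\tilde\psi$, $\tilde\psi/d$ and $\sqrt\nu\,b\tilde h$ are small. To see this, use \eqref{crest} for $d<R$, and use the smallness of $n$, $1/d$ and $b$ for $d>R$ when $R$ and $\omega$ are large. The equations and \eqref{comm} now give
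\begin{align}
(\mu+\partial_x+n)\tilde\psi+b\tilde h&=e,\qquad e:=\chi mf_1+\chi'm\psi,\label{e1}\\
(\mu+\partial_x+n)\tilde h-|D|\tilde\psi&=\text{small}.\label{e2}
\end{align}
By \eqref{e1}, $(\mu+\partial_x)\varphi$ is small. By \eqref{comm} with $M=\chi m$ and $M=\sqrt\nu\chi m$, so is $\sqrt\nu|D|\tilde\psi-|D|\varphi$.

Take the $L^2$ scalar products of \eqref{e1} with $|D|\tilde\psi$ and of \eqref{e2} with $b\tilde h$, and add the real parts. The mixed terms cancel. We have $\|b\tilde h\|_{L^2}\le C\cE^{1/2}$. We also have $\|d^{1/2}|D|e\|_{L^2(d\ge1)}\le C\Theta$, by the definition of $F$ and because $\chi'm\psi$ is $O(\Theta)$ in $H^1$ and supported in $\{1\le d\le2\}$. Consequently,
\[
\int\Big(\nu-\frac{b'}{2b}\Big)b|\tilde h|^2dx+\big\||D|^{1/2}\varphi\big\|_{L^2}^2+\|(\mu+\partial_x)\varphi\|_{L^2}^2\le\eta\cE+C_\eta\Theta^2 .
\]
By \eqref{asym},
\[
\frac{b'}b=-\frac1x+\frac1{\ell-x}+O(d^{\alpha-1}\ell^{-\alpha}).
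\]
The error is $o(\nu)$ uniformly as $\ell\to\infty$, so $\nu-b'/(2b)\ge\nu/4$. Finally, $|k|+|\mu+ik|^2\ge1/4$ for all real $k$. Thus the left side of the energy inequality is at least $\cE/4$, and we take $\eta=1/8$.
\end{proof}

In the next statement, the circle is identified with $(-\ell/2,\ell/2)$.

\begin{corollary}\label{cor-limit}
Consider a sequence as in Lemma \ref{lem-energy} with $\omega_j\to\infty$, $\mu_j\to\mu$, $\cN(u_j)=1$ and $F_j\to0$. A subsequence converges in the norm $\cN$ to a nonzero solution of
\begin{equation}\label{corner}
(\mu+L_0)u=0\qquad\text{on }\R\setminus\{0\}.
\end{equation}
The limit belongs to $Y_{-\delta}$ near zero and to $L^2(-\infty,-2)$. It satisfies \eqref{weak} with $\Theta=1$ for compactly supported $g$. If $u_j\in\mathcal D$, then
\begin{equation}\label{regular}
u=(c,0)+O(|x|^\delta)\qquad\text{as }x\to0 .
\end{equation}
\end{corollary}

\begin{proof}
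Lemma \ref{lem-crest} gives compactness in $L^1$ on bounded sets and the behavior at zero. By \eqref{energy}, the region $d>R$ contributes $O(1/R)$ to $\cN(u_j)$. Hence a subsequence converges and $\cN(u)=1$. The equation passes to the limit by \eqref{asym} and \eqref{kernel}. On the left of the crest, $\nu\ge1/d$ and $m\to d$ locally uniformly. Therefore \eqref{energy} and Fatou's lemma give $u\in L^2(-\infty,-2)$.
\end{proof}

\subsection*{Step 3: Liouville theorems for the corner flow}

We need the following fact, which is proven in the appendix.

\begin{lemma}\label{lem-difference}
Let $0<c<\pi/2$, and let $J$ be a constant diagonal matrix with entries $e^{i\phi_j}$, where $\pi/2\le|\phi_j|\le\pi$. Let $g$ be holomorphic and polynomially bounded in the half-strip $-7/4<\Re\sigma<-1/4$, $k=\Im\sigma>1$. Suppose that
\[
|g(\sigma-1)-Jg(\sigma)|\le o(1)|g(\sigma)|+Ce^{-ck}\qquad\text{as }k\to\infty,
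\]
uniformly for $-3/4<\Re\sigma<-1/4$. Then $g=O(e^{-ck})$ for $-3/2\le\Re\sigma\le-1/2$.
\end{lemma}

\begin{lemma}\label{lem-liouville}
Let $|\mu|=1$ and $\Re\mu\ge0$. Let $u$ be a solution of \eqref{corner} with $\cN(u)<\infty$ which belongs to $Y_{-\delta}$ near zero and satisfies \eqref{weak} for compactly supported $g$. Then $u=0$ in each of the following cases:
\begin{enumerate}
\item[(a)] $u$ satisfies \eqref{regular} and belongs to $L^2(-\infty,0)$;
\item[(b)] $\mu=1$, $u$ is real, and \eqref{weak} holds for every order $a\in\R$.
\end{enumerate}
\end{lemma}

\begin{proof}
By conjugation we may assume that $\Im\mu\ge0$. By \eqref{weak}, the Mellin integrals of $u(\pm x)$ converge for $-4<\Re\sigma<-\delta$ when they are defined with smooth cutoffs at infinity. We denote them by $\hat u_\pm=(\hat\psi_\pm,\hat h_\pm)$. They are holomorphic and grow at most polynomially in $k=\Im\sigma$. They determine $u$, being Fourier transforms of tempered distributions in $\log x$.

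For $-3<\Re\sigma<-\delta$ we test \eqref{corner} with $|x|^{-\sigma}$ and $|x|^{-\sigma}\sgn x$. This is allowed because the errors made by cutting these functions off near $0$ and $\infty$ tend to zero as functions of orders in $(\delta,3)$, and $L_0^t$ lowers the order by one. The result is the difference equation
\begin{equation}\label{mellin}
\mu U_e(\sigma-1)=-L_o(\sigma)U_o(\sigma),\qquad
\mu U_o(\sigma-1)=-L_e(\sigma)U_e(\sigma).
\end{equation}
As $k\to+\infty$, both $G_e$ and $G_o$ equal $-i\sigma+O(ke^{-\pi k/3})$. Hence
\begin{align*}
\mu\hat\psi_\pm(\sigma-1)&=\mp\sigma\hat\psi_\pm(\sigma)-\sqrt3\,\hat h_\pm(\sigma),\\
\mu\hat h_\pm(\sigma-1)&=\mp\sigma\hat h_\pm(\sigma)-i\sigma\hat\psi_\pm(\sigma)+O(ke^{-\pi k/3})\left(|\hat\psi_+(\sigma)|+|\hat\psi_-(\sigma)|\right).
\end{align*}
The function $\Gamma_0(\sigma)=\exp(\sigma-\sigma\log(-i\sigma))$ has modulus comparable to $k^{-\Re\sigma}$ in vertical half-strips, and $\Gamma_0(\sigma-1)/\Gamma_0(\sigma)=-i\sigma(1+o(1))$. Therefore the vectors $g_\pm=(\hat\psi_\pm,\sigma^{-1/2}\hat h_\pm)/\Gamma_0$ satisfy
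\begin{equation}\label{gpm}
g_\pm(\sigma-1)=\left(\mp\frac i\mu+o(1)\right)g_\pm(\sigma)+O(e^{-\pi k/3})\,|g_\mp(\sigma)| ,
\end{equation}
where $o(1)$ is a matrix.

(a) By \eqref{regular}, $U_o$ and $U_e$ extend holomorphically to $-4<\Re\sigma<\delta$, except for a possible simple pole of $\hat\psi_e$ at zero. Equation \eqref{mellin} extends with them. Consider
\[
B(\sigma)=\det\left(U_o(\sigma),\ \overline{U_e(-1-\bar\sigma)}\right).
\]
This function is holomorphic near the strip $-1\le\Re\sigma\le0$, except possibly at $\sigma=-1$. By \eqref{mellin},
\begin{equation}\label{forms}
\bar\mu B(ik)=Q_o(U_o(ik)),\qquad \mu B(ik-1)=-Q_e(U_e(ik)),
\end{equation}
with the Hermitian forms
\[
Q_{e,o}(a_1,a_2)=G_{e,o}(ik)|a_1|^2+\sqrt3\,|a_2|^2-2k\Im(a_1\bar a_2).
\]
Since $G_e(ik)=O(k^2)$, the second expression in \eqref{forms} is bounded as $k\to0$. The singularity at $-1$ is thus removable.

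Both right sides in \eqref{forms} are real. Repeated Schwarz reflection extends $B$ to an entire function whose modulus has period $2$ and grows at most polynomially. Such a function is constant. Lemma \ref{lem-difference}, applied to $g_+$ with $c=1$, shows that $\hat u_+(-\frac12+ik)$ decays exponentially as $k\to+\infty$. By Plancherel's theorem, $\hat u_-(-\frac12+ik)$ is square integrable. Hence $B(-\frac12+ik)$ is integrable over $k>2$, and so $B\equiv0$.

Finally, $G_o(0)=6/\pi$, so $Q_o$ is positive definite for small $k$. By \eqref{forms}, $U_o$ vanishes on a segment and hence identically. Then $U_e\equiv0$ by \eqref{mellin}.

(b) Now $U=(U_e,U_o)$ is holomorphic in the whole half-plane $\Re\sigma<-\delta$, where \eqref{mellin} holds by analytic continuation. The poles of $G_e$ and $G_o$ force
\begin{equation}\label{zeros}
\hat\psi_e(-3-6j)=\hat\psi_o(-6-6j)=0,\qquad j=0,1,2,\dots
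\end{equation}
Apply Lemma \ref{lem-difference} to the vector $(g_+,g_-)$, using \eqref{gpm} with $\mu=1$. Since $u$ is real, we obtain $U=O(e^{-c|k|})$ for $-3/2\le\Re\sigma\le-1/2$ and every $c<\pi/2$. By \eqref{mellin}, $|U(\sigma-1)|\le C|\sigma||U(\sigma)|$ if $\Re\sigma\le-1/2$ and $\operatorname{dist}(\sigma,\Z)\ge1/4$. Stirling's formula and the recurrence for Euler's function $\Gamma$ give
\[
|U(-\zeta)/\Gamma(\zeta)|\le C^{1+\Re\zeta}e^{\pi|\Im\zeta|/12},\qquad\Re\zeta\ge1/2,
\]
where the maximum principle is used near the integers.

Carlson's theorem \cite[Section 9.2]{Boas} states that a holomorphic function of exponential type in the closed right half-plane vanishes identically if it vanishes at the nonnegative integers and is $O(e^{c|y|})$ on the imaginary axis for some $c<\pi$. We apply it after the substitutions $\zeta=3+6\zeta'$ and $\zeta=6+6\zeta'$. By \eqref{zeros}, $\hat\psi_e=\hat\psi_o=0$. Thus $\psi=0$, and then $h=0$ by \eqref{corner}.
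\end{proof}

\subsection*{Step 4: The range of the linearized operator}

We return to the variable $\tau$ and set
\[
\|f\|_*=\sup d^{1-2\delta}\left(|f|+d|f_\tau|\right).
\]
This norm dominates the norm of $Y_{\delta-1}$.

\begin{lemma}\label{lem-resolvent}
There are $C_0,C,N>0$ such that
\[
\|u\|_{L^\infty}\le C|\lambda|^N\|(\lambda+L)u\|_*
\]
for all $u\in\mathcal D$ and all $\lambda$ with $\Re\lambda\ge C_0\log(2+|\lambda|)$.
\end{lemma}

\begin{proof}
Rescale with $\omega=|\lambda|$. If $C_0$ is large, then $\omega$ is large and Lemma \ref{lem-energy} applies. We have $\cN(u)\le CF$ for all large $\omega$, since otherwise Corollary \ref{cor-limit} would contradict Lemma \ref{lem-liouville}(a). By \eqref{crest} and \eqref{energy}, the asserted bound holds for the $L^2$ norm of $u$. The $L^\infty$ bound follows from \eqref{crest} with $\omega=1$ and $\mu=0$, because $Lu=(\lambda+L)u-\lambda u$ and $L^2\subset Y_{\delta-1}$.
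\end{proof}

The dual of $Y_{\delta-1}$ is $Y_{-\delta}$. The next lemma exhibits the extra condition mentioned in the introduction.

\begin{lemma}\label{lem-cokernel}
For every $\lambda\in\C$ there is a nonzero $g_\lambda\in Y^1_{-\delta}$, real if $\lambda$ is real, such that $(\lambda+L)g_\lambda^\sharp=0$ and
\begin{equation}\label{solvability}
\langle(\lambda+L)u,g_\lambda\rangle=0\qquad\text{for all }u\in\mathcal D .
\end{equation}
\end{lemma}

\begin{proof}
The embeddings of $Y_\delta^1$ into $L^1$ and $Y_{\delta-1}$ are compact. By \eqref{crest}, the range $\mathcal R=(\lambda+L)Y_\delta^1$ is therefore closed in $Y_{\delta-1}$. Test functions supported away from the crest are dense in $Y^1_\delta$. By \eqref{sharp}, the annihilator of $\mathcal R$ is $\mathcal Z^\sharp$, where $\mathcal Z$ is the kernel of $\lambda+L$ in $Y^1_{-\delta}$.

For $e\in\cM$, let $\tilde e=\chi_re(y)$ in the notation of the proof of Lemma \ref{lem-crest}. Then $(\lambda+L)\tilde e\in Y_{\delta-1}$, while $\tilde e\notin Y_\delta$ unless $e=0$. Whenever $(\lambda+L)\tilde e\in\mathcal R$, we can correct $\tilde e$ by an element of $Y^1_\delta$ to obtain an element of $\mathcal Z$. Thus
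\[
\dim\mathcal Z\ge\dim\cM-\operatorname{codim}\mathcal R=4-\dim\mathcal Z ,
\]
and so $\dim\mathcal Z\ge2$. Choose a nonzero $g_\lambda\in\mathcal Z^\sharp$ with $\langle(1,0),g_\lambda\rangle=0$. Since $L(1,0)=0$, it satisfies \eqref{solvability}. For real $\lambda$, we take its real or imaginary part.
\end{proof}

For large real $\lambda$, we normalize $g_\lambda$ by $\cN(g_\lambda^\sharp)=1$ in the variable $x=\lambda\tau$. By \eqref{crest} and \eqref{energy}, after increasing $N$,
\begin{equation}\label{gbound}
\|g_\lambda\|_{Y_{-\delta}}\le C\lambda^N .
\end{equation}

\begin{lemma}\label{lem-generic}
The set of $P\in C_I^\infty$ for which there is $c>0$ with
\begin{equation}\label{exceptional}
\langle(P_*,0),g_\lambda\rangle=O(e^{-c\sqrt\lambda})\qquad\text{as }\lambda\to+\infty
\end{equation}
is meagre.
\end{lemma}

\begin{proof}
This set is covered by the closed, convex, symmetric sets
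\[
\left\{P:\ |\langle(P_*,0),g_\lambda\rangle|\le je^{-\sqrt\lambda/j}\ \text{ for all }\lambda\ge j\right\},
\]
where $j$ runs over large integers. Suppose that one of them has an interior point, so that it is a neighborhood of zero. Write $g_\lambda^\sharp=(\psi_\lambda,h_\lambda)$, and call a quantity \emph{negligible} if it decays faster than every power of $\lambda$. Then $h_\lambda$ is negligible in a fixed negative Sobolev norm on some arc.

By \eqref{gbound} and ellipticity, every derivative of $(\psi_\lambda,h_\lambda)$ is polynomially bounded in $\lambda$ away from the crest. By interpolation, $h_\lambda$ is negligible in $C^1$ on a smaller arc. The equations
\[
G\psi_\lambda=(\lambda+\partial_\tau)h_\lambda,\qquad (\lambda+\partial_\tau)\psi_\lambda=-bh_\lambda
\]
show that $\partial_\tau H\psi_\lambda$ and $\psi_\lambda$ are negligible on a still smaller arc. After subtraction of a constant, $\psi_\lambda-iH\psi_\lambda$ is thus negligible on that arc. It is also the trace of a holomorphic function of $e^{-iw}$ in the unit disc with polynomially bounded Hardy norm. The logarithm of its modulus is subharmonic, so this function is negligible on compact subsets of the disc. Consequently,
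\begin{equation}\label{fourier}
\int\psi_\lambda e^{ij\xi}\,d\xi\quad\text{is negligible for every }j\in\Z\setminus\{0\}.
\end{equation}

Rescale with $\omega=\lambda$. We claim that \eqref{weak} now holds for all orders, and it suffices to consider noninteger ones. Let $g$ have order $a\in(3j,3j+3)$ with $j\geq1$. Write $g=\Pi\tilde g$, where $\Pi=\omega^{3j}(1-e^{-i\xi})^j$ has order $3j$ and $\tilde g$ has order $a-3j\in(0,3)$. The commutator $[H,\Pi]$ takes values in the trigonometric polynomials of degree at most $j$. Hence
\[
Hg=\Pi\cdot\left(H\tilde g-H\tilde g(0)\right)+\Pi_1,
\]
where $\Pi_1$ is such a polynomial and its coefficients are polynomially bounded in $\omega$. The first term has order $a$, since $G\tilde g$ has order $a-3j-1>-1$. Thus $Gg$ has order $a-1$ up to the term $\partial_x\Pi_1$, whose integral against $\psi_\lambda$ is negligible by \eqref{fourier}. The induction in the proof of Lemma \ref{lem-weak} therefore continues past $a=3$, which proves the claim.

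Corollary \ref{cor-limit} now gives a nonzero real solution of \eqref{corner} with $\mu=1$ that satisfies \eqref{weak} for all orders. This contradicts Lemma \ref{lem-liouville}(b).
\end{proof}

We define $\cP$ by removing from $C_I^\infty$ the meagre sets of Lemma \ref{lem-generic} for all sufficiently small $\delta$ of the form $1/j$.

Since $X\subset Y_{\delta-1}$, each $g_\lambda$ defines a nonzero continuous functional on $X$. By Lemma \ref{lem-crest} and \eqref{solvability}, this functional annihilates the range of $A-\lambda$. This proves the first assertion of Theorem \ref{thm-linear}.

Suppose that $u\in C([0,T];X)$ solves $u_t+Lu=0$ with $u(0)=(P_*,0)$. Then $u^\lambda=\int_0^Te^{-\lambda t}u\,dt$ belongs to $\dom(A)$, and
\[
(\lambda+L)u^\lambda=(P_*,0)-e^{-\lambda T}u(T).
\]
By \eqref{solvability} and \eqref{gbound}, $P$ satisfies \eqref{exceptional}. Hence $P\notin\cP$, and Theorem \ref{thm-linear} is proven.

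\section{Proof of Theorem \ref{thm-nonlinear}}

Suppose that a peaked solution with the pressure \eqref{gust} exists and equals the peaked Stokes wave for $t\le0$. We decrease $T$ when necessary, and constants may depend on the solution. We also decrease $\alpha$ so that $\alpha\le\alpha'$, and take a sufficiently small $\delta=1/j<\alpha/4$.

\subsection*{Step 1: The angle of the corner}

Stokes' classical argument extends to unsteady flow. For small $t$, the pair $(s_1,s_2)$ is close to $(2/3,1/3)$ and $p=0$ near the crest.

The first equation in \eqref{euler} says that $(V-\bar z_t)z_\xi$ is real. The two tangents at the crest are not parallel, so $v_0=\bar z_0'$. Since $s_2<s_1$, the next term shows that $c_1c_2(i\xi)^{s_1+s_2}$ is real for both signs of $\xi$. Hence $s_1+s_2=1$.

Differentiating the second equation in $\xi$ gives
\[
\Re[(V_t-i)z_\xi]+\Re[(\bar V-z_t)V_\xi]=0 .
\]
For small $t$, the moduli of these two terms are comparable to $|\xi|^{s_1-1}$ and $|\xi|^{2s_2-1}$. Thus $s_1=2/3$ and $s_2=1/3$. By \eqref{asym}, near the crest,
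\begin{equation}\label{expansion}
Z=z_0(t)+z_1(t)z_*+O(d^{2+\alpha}),\qquad v=v_0(t)+v_1(t)V_*+O(d^{1+\alpha}),
\end{equation}
with smooth coefficients. The remainder bounds persist under $\partial_t$ and $d^j\partial_\tau^j$. In particular, $u(t)$ is uniformly Lipschitz in $\tau$ and $h$ vanishes at the crest, so $u(t)$ is bounded in $\mathcal D$. Moreover, $u$ is smooth in $t$ with values in $L^\infty$.

\subsection*{Step 2: The nonlinear terms}

Put $E(t)=\sup_{s\le t}\|u(s)\|_{L^\infty}$, and write \eqref{exact} for $t>0$ as
\begin{equation}\label{forced}
u_t+Lu=f,\qquad f=-\varepsilon e^{-1/t}(P_*,0)+\mathcal Q .
\end{equation}

\begin{lemma}\label{lem-nonlinear}
There is $\vartheta>0$ such that
\[
\|\mathcal Q(t)\|_*\le CE(t)^{1+\vartheta}+C|\varepsilon|e^{-1/t}E(t)^\vartheta .
\]
\end{lemma}

\begin{proof}
Let $E_1=E(t)^{1-\eta}$, where $\eta>0$ is arbitrarily small. The holomorphic functions $V_*Z$ and $W-V_*Z$ are uniformly H\"older continuous in $\xi$. The imaginary part of the first and the real part of the second are bounded by $E$. Their oscillations are therefore $O(E\log(1/E))$. Also, $V_*Z$ vanishes at the crest.

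All derivatives $\partial_t^kd^j\partial_\tau^j$ of these two functions are bounded. By interpolation on products of dyadic intervals with $[t-1,t]$, each such derivative of $V_*Z$ and of $W-W(0,t)$ is $O(E_1)$. We have $v=(W_\xi-V_*Z_\xi)/z_\xi$ and $|z_\xi|\ge C^{-1}/d$. It follows that
\begin{equation}\label{outer}
|Z|+|Z_t|+d|Z_\tau|\le CE_1/d,\qquad |v|\le CE_1/d^2 .
\end{equation}

Define $r$ by $r^{3+\alpha}=E_1$. Comparing \eqref{outer} with \eqref{expansion} and its time derivative at $\tau=r$ and $\tau=2r$, we get
\[
|z_0|+|z_0'|\le Cr^{2+\alpha},\qquad |v_0|\le Cr^{1+\alpha},\qquad |z_1|+|z_1'|+|v_1|\le Cr^\alpha .
\]
Using \eqref{expansion} for $d\le r$ and \eqref{outer} for $d\ge r$, we obtain
\[
|Z|+|Z_t|+|Z_\tau|+|v|\le CE_1(d+r)^{-2}.
\]
The same bound holds after applying $d\,\partial_\tau$ to each of these functions. Hence the norm $\|\cdot\|_*$ of the quadratic terms in \eqref{exact} is at most
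\[
CE_1^2\sup_d\, d^{1-2\delta}(d+r)^{-4}\le CE_1r^{\alpha-2\delta}.
\]
For small $\eta$, this is a power of $E$ with exponent greater than one. The remaining term $\varepsilon e^{-1/t}(P(\Re z)-P_*)$ has norm at most $C|\varepsilon|e^{-1/t}r^{1+\alpha}$.
\end{proof}

\subsection*{Step 3: The size of the perturbation}

The function $u^\lambda=\int_0^Te^{-\lambda t}u\,dt\in\mathcal D$ is entire in $\lambda$ and satisfies
\begin{equation}\label{laplace}
(\lambda+L)u^\lambda=\int_0^Te^{-\lambda t}f\,dt-e^{-\lambda T}u(T).
\end{equation}
For large $\gamma$, the curve $\lambda=\gamma+2C_0\log(1+|y|)+iy$, $y\in\R$, lies in the region of Lemma \ref{lem-resolvent}. On this curve,
\[
\|u^\lambda\|_{L^\infty}\le C|\lambda|^N\mathcal B(\gamma),\qquad
\mathcal B(\gamma):=e^{-\gamma T}+\sup_{0\le s\le T}e^{-\gamma s}\|f(s)\|_* .
\]

To recover $u$, take $\phi\in C_c^\infty(0,1)$ with integral one and with vanishing moments of orders $1,\dots,k-1$. Let $\phi_\rho(t)=\rho^{-1}\phi(t/\rho)$ with $0<\rho\le1$. Then $\|u(t)-\phi_\rho*u(t)\|_{L^\infty}\le C_k\rho^k$ for $t\le T$. For $\Re\lambda\geq0$, the Laplace transform of $\phi_\rho$ decays faster than every power of $\rho|\lambda|$. We may therefore move the Laplace inversion integral for $\phi_\rho*(u\mathbf 1_{[0,T]})$ to the curve above. This gives
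\[
E(t)\le C_k\left(\rho^k+(\gamma/\rho)^{N_1}e^{\gamma t}\mathcal B(\gamma)\right),\qquad 0\le t\le T,
\]
with $N_1=N+2C_0T+2$ independent of $k$. We take $k\geq2N_1/\vartheta$ and optimize in $\rho$. Since $E$ is bounded, we obtain $E(t)^{1+\vartheta/2}\le C\gamma^{N_1}e^{\gamma t}\mathcal B(\gamma)$. By Lemma \ref{lem-nonlinear} and the inequality $\gamma s+1/s\ge2\sqrt\gamma$,
\begin{equation}\label{carleman}
\sup_{0\le t\le T}e^{-\gamma t}E(t)^{1+\vartheta/2}\le
C\gamma^{N_1}\Big(|\varepsilon|e^{-2\sqrt\gamma}+e^{-\gamma T}+\sup_{0\le s\le T}e^{-\gamma s}E(s)^{1+\vartheta}\Big).
\end{equation}

As $u$ is smooth in time and vanishes for $t\le0$, we have $E(s)=O(s^j)$ for every $j$. For large $\gamma$, the part $s\le\gamma^{-1/4}$ of the last supremum is thus absorbed by the left side. The remaining part is $O(e^{-\gamma^{3/4}})$. Hence the left side of \eqref{carleman} is at most $C\gamma^{N_1}e^{-2\sqrt\gamma}$. Choosing $\gamma=t^{-2}$ gives
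\[
E(t)^{1+\vartheta/2}\le Ct^{-2N_1}e^{-1/t}.
\]
By Lemma \ref{lem-nonlinear}, there is $c>0$ such that
\begin{equation}\label{Qsmall}
\|\mathcal Q(t)\|_*\le Ce^{-(1+c)/t},\qquad 0<t\le T .
\end{equation}

\subsection*{Step 4: Failure of the solvability condition}

Let $\varepsilon\ne0$, and pair \eqref{laplace} with $g_\lambda$ for large real $\lambda$. The left side vanishes by \eqref{solvability}. From \eqref{gbound}, \eqref{forced} and \eqref{Qsmall} we get
\[
|\varepsilon|\,|\langle(P_*,0),g_\lambda\rangle|\int_0^Te^{-\lambda t-1/t}dt\le C\lambda^Ne^{-2\sqrt{(1+c)\lambda}}.
\]
Restricting the integral to $[\lambda^{-1/2},\lambda^{-1/2}+\lambda^{-1}]$ shows that it is at least $\lambda^{-1}e^{-2\sqrt\lambda-1}$. Hence $P$ satisfies \eqref{exceptional}, which contradicts $P\in\cP$.

Let $\varepsilon=0$, and suppose that the solution leaves the peaked Stokes wave. After a translation in time, $E(t)=0$ for $t\le0$ and $E(t)>0$ for $t>0$. For large $\gamma$, let $t_\gamma$ be the first time at which $E^{\vartheta/2}=\gamma^{-N_1-1}$. In \eqref{carleman}, the part $s\le t_\gamma$ is absorbed by the left side, so
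\[
e^{-\gamma t}E(t)^{1+\vartheta/2}\le C\gamma^{N_1}e^{-\gamma t_\gamma}.
\]
Taking $t=t_{2\gamma}$ yields $t_\gamma-t_{2\gamma}\le C\gamma^{-1}\log\gamma$. Summing over dyadic multiples of $\gamma$, we find $t_\gamma\le C\gamma^{-1}\log\gamma$. Since $E(s)=O(s^j)$ for every $j$, the value $E(t_\gamma)$ decays faster than every power of $\gamma$. This contradicts the definition of $t_\gamma$ and completes the proof of Theorem \ref{thm-nonlinear}.

\appendix
\section*{Appendix: Proof of Lemma \ref{lem-difference}}

Let $M(k)$ be the maximum of $|g|$ on the segment $-3/2\le\Re\sigma\le-1/2$, $\Im\sigma=k$. By the difference relation, $|g|\le C(M(k)+e^{-ck})$ across the whole half-strip for large $k$.

Suppose that $e^{cp_j}M(p_j)\to\infty$ for some sequence $p_j\to\infty$. Since $M$ grows at most polynomially, the function $M(k)e^{-c|k-p_j|}$ attains its maximum over $k\ge2$ at some point $k_j$. Then
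\[
M(k)\le M(k_j)e^{c|k-k_j|},\qquad e^{ck_j}M(k_j)\ge e^{cp_j}M(p_j)\to\infty .
\]
In particular, $k_j\to\infty$. By Montel's theorem, a subsequence of $g(\sigma+ik_j)/M(k_j)$ converges locally uniformly in the full strip to a function $g_\infty\not\equiv0$ with
\[
g_\infty(\sigma-1)=Jg_\infty(\sigma),\qquad |g_\infty(\sigma)|\le Ce^{c|\Im\sigma|}.
\]

Let $\tilde g$ be a component of $g_\infty$, and let $e^{i\phi}$ be the corresponding entry of $J$. The function $e^{i\phi\sigma}\tilde g(\sigma)$ has period one. Its Fourier coefficients
\[
\int_{-3/2+ik}^{-1/2+ik}\tilde g(\sigma)e^{i(\phi+2\pi n)\sigma}d\sigma,\qquad n\in\Z,
\]
do not depend on $k$ and are bounded by $Ce^{c|k|-(\phi+2\pi n)k}$. Since $|\phi+2\pi n|\ge\pi/2>c$, letting $k\to+\infty$ or $k\to-\infty$ shows that they all vanish. Hence $g_\infty\equiv0$, a contradiction. \qed

\end{document}
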